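\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,mathtools,esint}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\data}{\mathtt{data}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\df}{\mathsf{d}}
\newcommand{\sh}{\mathsf{s}}

\title[The Boltzmann equation with arbitrary angular kernels]{Conditional regularity for the Boltzmann equation with arbitrary angular kernels}
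\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Boltzmann equation, Debye--Yukawa potential, Mixed local and nonlocal operators, De Giorgi iteration, Velocity averaging}

\begin{document}

\begin{abstract}
We prove a priori estimates under hydrodynamic bounds for the spatially inhomogeneous Boltzmann equation with collision kernel
\[ |v-v_*|^{\gamma}\,b(\cos\theta),\qquad 0\le\gamma\le2, \]
where $b$ is any angular kernel with finite momentum transfer. Smoothness always propagates, and it does so uniformly in time if $b$ is not integrable. Under an Osgood condition, which is satisfied by the logarithmic Debye--Yukawa kernels, we also obtain instantaneous $C^\infty$ estimates.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Boltzmann equation
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf=Q(f,f)\qquad\text{in }[0,T)\times\T^3\times\R^3,
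\end{equation}
where $0<T\le\infty$, $\T=\R/2\pi\mathbb Z$,
\[
Q(F,G)(v)\coloneqq\int_{\R^3}\int_{\mathbb S^2}|v-v_*|^\gamma b(\cos\theta)\big(F(v_*')G(v')-F(v_*)G(v)\big)\,d\sigma dv_*,
\]
and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=v+v_*-v',\qquad\cos\theta=\frac{v-v_*}{|v-v_*|}\cdot\sigma .
\]
The angular kernel $b\ge0$ is measurable and, after the usual symmetrization, vanishes for $\theta>\pi/2$. Writing $d\beta\coloneqq2\pi b(\cos\theta)\sin\theta\,d\theta$, we require only that
\begin{equation}\label{eq:ker}
0\le\gamma\le2,\qquad 0<\int_0^{\pi/2}\theta^2\,d\beta<\infty .
\end{equation}

Such an operator has no order. Its strength at the frequency $\lambda\ge1$ is measured by
\begin{equation}\label{eq:psi}
\psi(\lambda)\coloneqq\int\min\{1,\lambda^2\theta^2\}\,d\beta=\cN(\lambda)+a(\lambda)\lambda^2,\qquad
\cN(\lambda)\coloneqq\int_{\theta>1/\lambda}d\beta,\quad a(\lambda)\coloneqq\int_{\theta\le1/\lambda}\theta^2d\beta .
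\end{equation}
The first summand is a jump rate. The second is the symbol of a local diffusion whose coefficient $a(\lambda)$ degenerates as $\lambda\to\infty$. Either may dominate, and they may exchange roles infinitely often. The problem thus belongs both to the conditional regularity theory of kinetic equations and to the theory of mixed local and nonlocal energies.

Conditional regularity asks whether a solution of \eqref{eq:B} stays smooth as long as its mass, energy and entropy densities are under control. The known results depend strongly on the form of $b$. Those closest to ours are the following.
\begin{itemize}
\item If $d\beta\eqsim\theta^{-1-2s}d\theta$ with $0<s<1$ and $0\le\gamma+2s\le2$, then hydrodynamic bounds imply $C^\infty$ estimates. This is the theorem of Imbert and Silvestre \cite{IS22}, which builds on \cite{Si,IMS,IS20,IS21}. Earlier results \cite{AMUXY10,CH} assumed high Sobolev regularity, and the hydrodynamic assumptions were later relaxed in \cite{FRW}. See also \cite{GHS,HJKLP} for other recent results on large data.
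\item If one only knows that $\int d\beta=\infty$, then the entropy dissipation controls a norm with symbol $\psi$ \cite{ADVW}, and renormalized solutions are strongly compact \cite{AV}. These results give no pointwise information.
\item Screened potentials of Debye--Yukawa type are modeled by
\begin{equation}\label{eq:DY}
d\beta\eqsim\theta^{-1}\big(\log(\pi/\theta)\big)^{m}\,d\theta,\qquad m>0 .
\end{equation}
For these kernels, smoothing has been proved for the spatially homogeneous equation with $\gamma=0$; see \cite{MUXY,BHRV,TW}.
\end{itemize}
As far as we know, conditional regularity for \eqref{eq:B} has remained open for \eqref{eq:DY}, and hence for general non-integrable kernels. The proof in \cite{IS22} passes through linear H\"older and Schauder estimates, which rest on scaling and on the Sobolev inequality. For \eqref{eq:DY} there is no scaling, and the energy space embeds into no $L^p$ with $p>2$.

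We resolve this problem for all kernels satisfying \eqref{eq:ker}. Our results include integrable kernels, for which propagation of regularity was anticipated in \cite[Section~1.1.2]{IS22}.

For the pointwise bound we adapt an idea of Byun, Lee and Song \cite{BLS}. They studied the sum of a fractional energy and a local energy with a degenerate modulating coefficient, and decided level by level which of the two is larger. In the nonlocal phase they used the cross term in the Caccioppoli inequality, which goes back to \cite{CCV,Co}. In the other phase they used the local energy. In Lemma~\ref{lem:phase} we apply this alternative to the two summands in \eqref{eq:psi}. In the nonlocal phase the cross term cancels the source term in the level set inequality. In the local phase the dissipation exceeds that term by a power of the frequency. Both cases lead to a superlinear De Giorgi recursion, although no Sobolev inequality is available.

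From boundedness we go directly to smoothness, without any H\"older or Schauder estimate. We show in Lemma~\ref{lem:tri} that $Q(F,G)$ is controlled by a \emph{negative} Sobolev norm of $F$. By velocity averaging, this norm is more regular in $x$ than the solution itself. The gain is a fixed power, regardless of $b$, and it makes all nonlinear terms in a high order energy estimate sublinear.

\subsection{Assumptions and main results}
As in \cite{IS22}, our results are a priori estimates.

\begin{definition}
A solution of \eqref{eq:B} is a nonnegative function $f\in C^\infty([0,T)\times\T^3;\mathcal S(\R^3))$ which satisfies \eqref{eq:B} pointwise. We write $f_0\coloneqq f(0,\cdot,\cdot)$.
\end{definition}

With $\jb v\coloneqq(1+|v|^2)^{1/2}$, we assume that for every $(t,x)$
\begin{equation}\label{eq:hyd}
\int f\,dv\ge m_0>0,\qquad\int f\jb v^2\,dv\le E_0,\qquad\int f\log f\,dv\le H_0
\end{equation}
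and
\begin{equation}\label{eq:mom}
\int f\jb v^\gamma\psi(\jb v)\,dv\le E_1 .
\end{equation}
Condition \eqref{eq:mom} follows from \eqref{eq:hyd} whenever $\psi(\lambda)\le c\lambda^{2-\gamma}$. This holds for every $b$ if $\gamma=0$, and for all integrable and all Debye--Yukawa kernels if $\gamma<2$. For power laws it is the condition $\gamma+2s\le2$ of \cite{IS22}. We abbreviate
\[ \data\coloneqq(\gamma,b,m_0,E_0,E_1,H_0). \]
Some of the statements involve the non-cutoff condition
\begin{equation}\label{eq:nc}
\int d\beta=\infty,\qquad\text{that is,}\qquad\lim_{\lambda\to\infty}\psi(\lambda)=\infty,
\end{equation}
or the stronger Osgood condition
\begin{equation}\label{eq:osg}
\int_1^\infty\frac{d\lambda}{\lambda\psi(\lambda)}<\infty .
\end{equation}

We begin with the pointwise bound.

\begin{theorem}[Boundedness]\label{thm:bdd}
Assume \eqref{eq:ker}, and let $f$ be a solution satisfying \eqref{eq:hyd} and \eqref{eq:mom}.
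\begin{itemize}
\item[(i)] If \eqref{eq:nc} holds, then $f\le\max\{\|f_0\|_{L^\infty},c\}$ with $c=c(\data)$.
\item[(ii)] If \eqref{eq:osg} holds, then $f\le c(\data,\tau)$ for $t\ge\tau$, for every $\tau>0$.
\end{itemize}
\end{theorem}

The next theorem shows that no singularity can form while the hydrodynamic bounds hold.

\begin{theorem}[Propagation of smoothness]\label{thm:prop}
Assume \eqref{eq:ker} and $T<\infty$, and let $f$ be a solution satisfying \eqref{eq:hyd} and \eqref{eq:mom}. Then for all integers $j,q\ge0$,
\begin{equation}\label{eq:main}
\jb v^q|\nabla^j_{t,x,v}f|\le c
\end{equation}
in $[0,T)\times\T^3\times\R^3$, where $c$ depends only on $\data,j,q,T$ and finitely many of the norms $\|\jb v^{N}\nabla_{x,v}^{i}f_0\|_{L^\infty}$. If \eqref{eq:nc} holds, then $c$ is independent of $T$, and $T=\infty$ is allowed.
\end{theorem}

Under \eqref{eq:osg}, the regularity of the initial datum plays no role.

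\begin{theorem}[Smoothing]\label{thm:sm}
Assume \eqref{eq:ker} and \eqref{eq:osg}, and let $f$ be a solution satisfying \eqref{eq:hyd} and \eqref{eq:mom}. Let $\tau>0$ and let $j,q\ge0$ be integers. If $\gamma>0$, then \eqref{eq:main} holds in $[\tau,T)\times\T^3\times\R^3$ with $c=c(\data,j,q,\tau)$. If $\gamma=0$, the same is true with $c$ depending in addition on $\|\jb v^Nf_0\|_{L^\infty}$ for some $N=N(\data,j,q)$.
\end{theorem}

\begin{remark}
For \eqref{eq:DY} we have $\psi(\lambda)\eqsim(1+\log\lambda)^{1+m}$. Hence all three theorems apply for every $m>0$ and $0\le\gamma<2$, under \eqref{eq:hyd} alone. The range $m>0$ is the natural one, since for $m\le0$ even the multiplier $e^{-t\psi(\jb\xi)}$ does not map $L^2$ into $C^\infty$. We do not claim that \eqref{eq:osg} is necessary on finer scales, and we do not treat soft potentials or weak solutions.
\end{remark}

Section~\ref{sec:2} contains notation and estimates for the collision and transport operators. Theorem~\ref{thm:bdd} is proved in Section~\ref{sec:3}, and decay for large velocities in Section~\ref{sec:4}. Section~\ref{sec:5} contains the proofs of Theorems~\ref{thm:prop} and \ref{thm:sm}.

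\section{Preliminaries}\label{sec:2}
From now on \eqref{eq:ker} holds, and $f$ is a solution satisfying \eqref{eq:hyd} and \eqref{eq:mom}. The letter $c$ stands for constants $c\ge1$ depending on $\data$ and on the exponents in the statement at hand, and $A\eqsim B$ means $A/c\le B\le cA$. We put
\[ D_t\coloneqq\partial_t+v\cdot\nabla_x,\qquad d\nu\coloneqq\jb v^\gamma dv . \]
Replacing $(f,b)$ by $(\psi(1)f,b/\psi(1))$, we may assume $\psi(1)=1$. Then
\begin{equation}\label{eq:dbl}
1\le\psi(\lambda)\le\psi(r\lambda)\le r^2\psi(\lambda)\qquad(r,\lambda\ge1).
\end{equation}
By \eqref{eq:hyd}, the functions $f(t,x,\cdot)$ are tight and equi-integrable. Thus there are $R_0,L_0\ge1$ and $r_0\in(0,1)$, depending on $\data$, such that $\tilde f\coloneqq\min\{f,L_0\}\one_{B_{R_0}}$ satisfies
\begin{equation}\label{eq:core}
\int_{\R^3\setminus B}\tilde f\,dv\ge\frac{m_0}2\qquad\text{for every ball $B$ of radius }2r_0 .
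\end{equation}
In particular, $f*|\cdot|^\gamma\eqsim\jb v^\gamma$.

For fixed $v,v_*,\theta$ we have
\begin{equation}\label{eq:vp}
v'=v-\sin^2\tfrac\theta2\,(v-v_*)+\tfrac12\sin\theta\,|v-v_*|\,\omega,
\end{equation}
where $\omega$ runs over the unit circle orthogonal to $v-v_*$. Note that $|v'-v_*|=\cos\frac\theta2|v-v_*|$ and $v-v'\perp v'-v_*$. The symbol $\fint$ always denotes an average over a circle, and $g'\coloneqq g(v')$. We write
\[ \int X\,d\Pi_F\coloneqq\int\left[\iint F(v_*)|v-v_*|^\gamma\fint X\,d\omega\,dv_*dv\right]d\beta , \]
so that the weak form of $Q$ reads
\begin{equation}\label{eq:weak}
\int Q(F,G)\varphi\,dv=\int G(\varphi'-\varphi)\,d\Pi_F .
\end{equation}

Let $C_{\alpha,r}(y)$ be the circle of vectors of length $r|y|$ which make the angle $\alpha$ with $y$. Then
\begin{equation}\label{eq:cv}
\int_{\R^3}\fint_{C_{\alpha,r}(y)}X(y,\bar y)\,d\bar y\,dy=r^{-3}\int_{\R^3}\fint_{C_{\alpha,1/r}(\bar y)}X(y,\bar y)\,dy\,d\bar y .
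\end{equation}
Indeed, both sides define rotation invariant measures on the same set of pairs, with the same distribution of $|y|$. Set
\[ \eta\coloneqq\tan\tfrac\theta2,\qquad\varrho\coloneqq\cos^{3+\gamma}\tfrac\theta2,\qquad v^\sharp\coloneqq v+\eta|v-z|\omega\quad(\omega\perp v-z,\ |\omega|=1). \]
Applying \eqref{eq:cv} to $y=v-v_*$ and $\bar y=v'-v_*$, we get for each $\theta$
\begin{equation}\label{eq:cv2}
\iint F(v_*)|v-v_*|^\gamma\fint X(v,v')\,d\omega\,dv_*dv=\frac1\varrho\iint F(z)|v-z|^\gamma\fint X(v^\sharp,v)\,d\omega\,dzdv .
\end{equation}
With $c_b\coloneqq\int(\varrho^{-1}-1)\,d\beta<\infty$, this gives the familiar decomposition (cf.\ \cite{ADVW,Si})
\begin{equation}\label{eq:carl}
\begin{gathered}
Q(F,G)=\cL_FG+c_b\,(F*|\cdot|^\gamma)\,G,\\
\cL_FG(v)\coloneqq\iint F(z)|v-z|^\gamma\fint\big(G(v^\sharp)-G(v)\big)\,d\omega\,dz\,\frac{d\beta}\varrho ,
\end{gathered}
\end{equation}
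for rapidly decreasing $F$ and $G\in W^{2,\infty}$.

We turn to function spaces in the variable $v$. We write $\|\cdot\|$ for the norm of $L^2(\R^3)$, and
\[ \|g\|_{\pm\psi}\coloneqq\|\psi(\jb\xi)^{\pm1/2}\hat g\|,\qquad\|g\|_*\coloneqq\|\jb\xi^{-1/4}\hat g\| . \]
An additional index $N\ge0$ means that $g$ is replaced by $\jb v^Ng$, as in $\|g\|_N$ or $\|g\|_{\psi,N}$. With $m_\theta(\xi)\coloneqq\min\{1,\theta\jb\xi\}$ we have
\begin{equation}\label{eq:K}
\|g\|_\psi^2=\int\|m_\theta\hat g\|^2\,d\beta,\qquad\|m_\theta\hat g\|\eqsim\inf_{g=g_0+g_1}\big(\|g_0\|+\theta\|g_1\|_{H^1}\big).
\end{equation}
Therefore linear estimates which hold in $L^2$ and in $H^1$ also hold for $\|\cdot\|_\psi$. In particular, by interpolation and duality, multiplication by $\varphi$ has norm at most $c\|\varphi\|_{W^{1,\infty}}$ for each of $\|\cdot\|_{\pm\psi}$ and $\|\cdot\|_*$.

Let $P_\mu$, $\mu=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections in $v$, with frequencies in $\{\mu/2\le|\xi|\le2\mu\}$ for $\mu\ge2$. The dyadic description of polynomially weighted Sobolev spaces \cite[Section~4.2]{ET} and \eqref{eq:K} yield
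\begin{equation}\label{eq:LP}
\|g\|_N^2\eqsim\sum_\mu\|P_\mu g\|_N^2,\qquad\|g\|_{*,N}^2\eqsim\sum_\mu\mu^{-1/2}\|P_\mu g\|_N^2,\qquad\|g\|_{\psi,N}^2\eqsim\sum_\mu\psi(\mu)\|P_\mu g\|_N^2 .
\end{equation}
By H\"older's inequality, each of these three norms satisfies
\begin{equation}\label{eq:int}
\|g\|_{\bullet,N}\le c\|g\|_\bullet^{1-\ep}\|g\|_{\bullet,N/\ep}^\ep\qquad(0<\ep<1).
\end{equation}

Finally, collisions and transport balance when the velocity frequency $\lambda$ and the space frequency $K$ are related by $K=\Lambda(\lambda)\coloneqq\lambda\psi(\lambda)$. For $K\ge1$ we define
\[ \ell(K)\coloneqq\Lambda^{-1}(K),\qquad\phi(K)\coloneqq\psi(\ell(K))^{1/2}=(K/\ell(K))^{1/2}. \]
Then $\phi(1)=1$, and \eqref{eq:dbl} gives, for $r\ge1$,
\begin{equation}\label{eq:Lam}
r\Lambda(\lambda)\le\Lambda(r\lambda)\le r^3\Lambda(\lambda),\qquad\ell(K)\ge K^{1/3},\qquad\phi(K)\le\phi(rK)\le r^{1/2}\phi(K).
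\end{equation}

\subsection{Useful lemmas}
The first lemma is a weighted form of the coercivity estimate of \cite{ADVW}.

\begin{lemma}\label{lem:coer}
Let $q\ge0$, and let $g$ be a Schwartz function or a compactly supported Lipschitz function. Then at every $(t,x)$,
\[ \int(g'-g)^2\jb{v'}^{2q}\,d\Pi_f\ge\frac1c\|g\|_{\psi,q+\gamma/2}^2-c\|g\|_{q+\gamma/2}^2 . \]
\end{lemma}
\begin{proof}
It is proved in \cite[Sections~5 and 6]{ADVW} that if $0\le F\le L_0\one_{B_{R_0}}$ and $\int F\ge m_0/2$, then
\begin{equation}\label{eq:ADVW}
\iiint F(v_*)\fint(g'-g)^2\,d\omega\,dv_*dv\,d\beta\ge\frac1c\iint\min\{1,\theta^2|\xi|^2\}|\hat g(\xi)|^2\,d\xi\,d\beta .
\end{equation}
The last integral is at least $\|g\|_\psi^2-\|g\|^2$.

Take a finite smooth partition of unity $\chi_0,\dots,\chi_J$ of $\R^3$ such that $\chi_0=0$ in $B_{R_0+1}$ and each other $\chi_i$ is supported in a ball $B_{r_0}(v_i)$. Put $F_0\coloneqq\tilde f$, $F_i\coloneqq\tilde f\one_{\R^3\setminus B_{2r_0}(v_i)}$ and $w_i\coloneqq\chi_i\jb v^{q+\gamma/2}$. If $F_i(v_*)>0$, then
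\[ w_i(v')^2\le c|v-v_*|^\gamma\jb{v'}^{2q},\qquad|w_i(v')-w_i(v)|\le c\theta\jb v^{q+\gamma/2}. \]
The first bound holds because $|v-v_*|\ge|v'-v_*|\ge\jb{v'}/c$ when $w_i(v')\ne0$. For the second, note that $|v'-v|\le c\theta\jb v$, and that $\jb y\eqsim\jb v$ and $|\nabla w_i(y)|\le c\jb y^{q+\gamma/2-1}$ on the segment $[v,v']$. By \eqref{eq:core} we may apply \eqref{eq:ADVW} to $F_i$ and $w_ig$. Since $(w_ig)'-w_ig=w_i'(g'-g)+(w_i'-w_i)g$, summing over $i$ proves the lemma.
\end{proof}

The point of the next lemma is the negative norm of $F$. The Fourier representation in its proof is taken from \cite{AMUXY12}, and the gain is related to the smoothing property of the gain operator \cite{BD98}.

\begin{lemma}\label{lem:tri}
For $N\ge0$ and $F,G\in\mathcal S(\R^3)$,
\[ \|Q(F,G)\|_{-\psi,N}\le c\|F\|_{*,N+8}\|G\|_{\psi,N+8}. \]
\end{lemma}
\begin{proof}
Suppose first that $F$ and $G$ are supported in $B_R$, $R\ge1$. Then we can replace $|\cdot|^\gamma$ by $\Phi\coloneqq|\cdot|^\gamma\chi(\cdot/R)$, where $\chi\in C_c^\infty$ is radial and equals $1$ in $B_2$. By scaling,
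\[ |\nabla^j\hat\Phi(\zeta)|\le cR^7\jb\zeta^{-3}\qquad(j=0,1,2). \]
Write $Q(F,G)=\int Q_\theta\,d\beta$, and let $\xi^\pm\coloneqq(\xi\pm|\xi|\sigma)/2$, where the unit vector $\sigma$ makes the angle $\theta$ with $\xi$. Bobylev's identity $\fint e^{-iv'\cdot\xi}d\omega=e^{-iv\cdot\xi}\fint e^{i(v-v_*)\cdot\xi^-}d\sigma$ and \eqref{eq:weak} give, up to a numerical factor,
\[ \hat Q_\theta(\xi)=\int\hat F(\zeta)\hat G(\xi-\zeta)\,\mathsf k(\xi,\zeta)\,d\zeta,\qquad\mathsf k(\xi,\zeta)\coloneqq\fint\hat\Phi(\zeta-\xi^-)\,d\sigma-\hat\Phi(\zeta). \]
We claim that
\begin{equation}\label{eq:claim}
I(\zeta)\coloneqq\frac{\jb\zeta^{1/4}|\mathsf k(\xi,\zeta)|}{m_\theta(\xi)m_\theta(\xi-\zeta)}\qquad\text{satisfies}\qquad\|I\|_{L^2}\le cR^7\quad\text{for all }\xi,\theta .
\end{equation}
We will use that $m_\theta(y)\le2\jb\zeta m_\theta(y-\zeta)$ for all $y,\zeta$.

Let $\theta\jb\xi\le1$. Since $|\xi^-|\le\theta|\xi|\le1$ and $\fint\xi^-d\sigma=\sin^2\frac\theta2\,\xi$, Taylor's formula gives $|\mathsf k|\le cR^7m_\theta(\xi)^2\jb\zeta^{-3}$. Hence $I\le cR^7\jb\zeta^{-7/4}$, which is square integrable.

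Let $\theta\jb\xi>1$. Then $m_\theta(\xi)=1$ and $m_\theta(\xi^+)\ge1/2$. As $\xi-\zeta=\xi^+-(\zeta-\xi^-)$ and $\jb\zeta\le2\jb{\theta\xi}\jb{\zeta-\xi^-}$, we get
\[ I\le cR^7\left(\jb\zeta^{-7/4}+\jb{\theta\xi}^{1/4}\fint\jb{\zeta-\xi^-}^{-7/4}\,d\sigma\right). \]
Now $\int\jb{\zeta-y_1}^{-7/4}\jb{\zeta-y_2}^{-7/4}d\zeta\le c\jb{y_1-y_2}^{-1/2}$. The point $\xi^-$ runs over a circle of radius $\frac12|\xi|\sin\theta$, and the mean of $\jb{y_1-y_2}^{-1/2}$ over pairs of points on this circle is at most $c\jb{\theta\xi}^{-1/2}$. This proves \eqref{eq:claim}.

By \eqref{eq:claim} and the Cauchy--Schwarz inequality in $\zeta$, we have $\|\hat Q_\theta/m_\theta\|\le cR^7\|F\|_*\|m_\theta\hat G\|$. Pairing with a test function, integrating in $\beta$ and using \eqref{eq:K}, we obtain $\|Q(F,G)\|_{-\psi}\le cR^7\|F\|_*\|G\|_\psi$. Since $Q(F,G)$ is supported in $B_{2R}$, the weight $\jb v^N$ costs a factor $cR^N$.

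In general, split $F=\sum_{i\ge0}F_i$ and $G=\sum_{j\ge0}G_j$ smoothly into pieces supported where $\jb v\eqsim2^i$ and $\jb v\eqsim2^j$. Then $\|F_i\|_*\le c2^{-(N+8)i}\|F\|_{*,N+8}$, and likewise for $G_j$. Use the previous case with $R=c2^{\max\{i,j\}}$ and sum.
\end{proof}

Next we give a velocity averaging lemma. Its proof follows the characteristics in Fourier variables, as in \cite{BD99}. We denote by $g_\kappa$, $\kappa\in\mathbb Z^3$, the Fourier coefficients of $g$ in $x$.

\begin{lemma}\label{lem:av}
For $g\in C^\infty([t_0,t_1]\times\T^3;\mathcal S(\R^3))$,
\[ \int_{t_0}^{t_1}\sum_{\kappa\ne0}|\kappa|^{1/6}\phi(|\kappa|)^2\|g_\kappa\|_*^2\,dt\le c\int_{\T^3}\|g(t_0)\|^2\,dx+c\int_{t_0}^{t_1}\!\!\int_{\T^3}\big(\|g\|_\psi^2+\|D_tg\|_{-\psi}^2\big)\,dxdt . \]
\end{lemma}
\begin{proof}
Put $S\coloneqq D_tg$, fix $\kappa\ne0$ and let $\ell\coloneqq\ell(|\kappa|)$. Since $\frac d{dt}\hat g_\kappa(t,\xi-t\kappa)=\hat S_\kappa(t,\xi-t\kappa)$,
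\[ \int\sup_{t_0\le t\le t_1}|\hat g_\kappa(t,\xi-t\kappa)|^2\,d\xi\le\|g_\kappa(t_0)\|^2+\int_{t_0}^{t_1}\big(\|g_\kappa\|_\psi^2+\|S_\kappa\|_{-\psi}^2\big)\,dt\eqqcolon A_\kappa . \]
For every $\xi$ we have
\[ \int_{\{t:\jb{\xi-t\kappa}\le\ell\}}\jb{\xi-t\kappa}^{-1/2}\,dt\le\frac{c\ell^{1/2}}{|\kappa|}=\frac c{\ell^{1/2}\psi(\ell)}, \]
while $\jb\xi^{-1/2}\le\psi(\jb\xi)/(\ell^{1/2}\psi(\ell))$ for $\jb\xi>\ell$. Therefore $\ell^{1/2}\psi(\ell)\int_{t_0}^{t_1}\|g_\kappa\|_*^2\,dt\le cA_\kappa$. Now use \eqref{eq:Lam} and sum over $\kappa$.
\end{proof}

The last lemma is Serre's compensated integrability inequality in dimension four.

\begin{lemma}[\cite{Se}]\label{lem:serre}
Let $\mathbf A$ be a compactly supported $C^1$ field of symmetric positive semidefinite $4\times4$ matrices on $\R^4$, and let $\operatorname{Div}\mathbf A$ be its row-wise divergence. Then, with an absolute constant $c$,
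\[ \int_{\R^4}(\det\mathbf A)^{1/3}\le c\|\operatorname{Div}\mathbf A\|_{L^1(\R^4)}^{4/3}. \]
\end{lemma}

\section{Caccioppoli estimates and boundedness}\label{sec:3}
In this section \eqref{eq:nc} is in force. The following estimate retains both the dissipation and the cross term. For power law kernels, the latter was used to bound solutions in \cite{Si,OS}.

\begin{lemma}\label{lem:cacc}
There are $\mu_0,c_0,c_1\ge2$, depending on $\data$, with the following property. For $\mu\ge\mu_0$, $k\ge0$ and $h\coloneqq(f-k)_+$, at every $(t,x)$,
\begin{equation}\label{eq:ca1}
\int Q(f,f)h\,dv+\frac{\psi(\mu)}{c_1}\int h^2\,d\nu\le c_1(\mu^5+k).
\end{equation}
If $|\{v:f(t,x,v)>l\}|\le(c_0\mu^3)^{-1}$ for some $0<l\le k$, then also
\begin{equation}\label{eq:ca2}
\int Q(f,f)h\,dv+\frac{\psi(\mu)}{c_1}\int h^2\,d\nu\le\left(c_1k-\frac{(k-l)\cN(\mu)}{c_1}\right)\int h\,d\nu .
\end{equation}
\end{lemma}
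\begin{proof}
We have
\[ f(h'-h)=k(h'-h)+\tfrac12(h'^2-h^2)-\tfrac12(h'-h)^2-(k-f)_+h' . \]
We insert this into \eqref{eq:weak}, and use \eqref{eq:cv2} for the first two terms and Lemma~\ref{lem:coer} for the third. With $H\coloneqq\jb v^{\gamma/2}h$, this gives
\[ \int Q(f,f)h\,dv+\frac1c\|H\|_\psi^2+\mathcal C\le c\|H\|^2+ck\int h\,d\nu,\qquad\mathcal C\coloneqq\int(k-f)_+h'\,d\Pi_f\ge0 . \]
Discarding the frequencies $\jb\xi\le\mu$, we find $\|H\|_\psi^2\ge\psi(\mu)(\|H\|^2-c\mu^3\|H\|_{L^1}^2)$. By \eqref{eq:nc}, the term $c\|H\|^2$ can be absorbed if $\mu_0$ is large. Since $\|H\|_{L^1}\le\int h\,d\nu\le E_0$, \eqref{eq:ca1} follows.

Now let $E\coloneqq\{f>l\}$ satisfy $|E|\le(c_0\mu^3)^{-1}$. Then $\|H\|_{L^1}^2\le|E|\|H\|^2$, so that $\|H\|_\psi^2\ge\frac12\psi(\mu)\|H\|^2$ if $c_0$ is large. It remains to bound $\mathcal C$ from below. By \eqref{eq:cv2},
\[ \mathcal C\ge\frac{k-l}c\int h(v)\int_{\theta>1/\mu}\left[\int_{\R^3\setminus B_{r_0}(v)}\tilde f(z)\fint\big(1-\one_E(v^\sharp)\big)\,d\omega\,dz\right]d\beta\,d\nu . \]
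For $\theta>1/\mu$ and large $c_0$, \eqref{eq:cv} with $\alpha=\pi/2$ gives
\[ \int\tilde f(z)\fint\one_E(v^\sharp)\,d\omega\,dz\le L_0\eta^{-3}|E|\le\frac{8L_0}{c_0}\le\frac{m_0}4 . \]
By \eqref{eq:core} the square bracket is at least $m_0/4$, and \eqref{eq:ca2} follows.
\end{proof}

For the next two lemmas we fix $k_0\ge1$ and $\lambda\ge\mu_0$ with $\delta\coloneqq4c_1^2/\psi(\lambda)\le1/3$. Note that $\delta^{-1}\le\psi(\lambda)\le\lambda^2$. We set
\[ k_i\coloneqq(1+i\delta)k_0,\qquad h_i\coloneqq(f-k_i)_+\qquad(i=0,1,2,3), \]
\[ \Gamma\coloneqq\frac{\psi(\lambda^2)}{c_1},\qquad\Sigma\coloneqq\left\{(t,x):|\{v:f(t,x,v)>k_2\}|>(c_0\lambda^6)^{-1}\right\}. \]
The following lemma is the counterpart of the alternative in \cite[Lemma~4.2]{BLS}.

\begin{lemma}\label{lem:phase}
At every $(t,x)$,
\[ \int Q(f,f)h_3\,dv+\Gamma\int h_3^2\,d\nu\le\frac{c\,\Gamma}{\lambda^2}\int h_0^2\,d\nu+c\lambda^{10}k_0^2\,\one_\Sigma . \]
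\end{lemma}
\begin{proof}
On $\Sigma$ this follows from \eqref{eq:ca1} with $\mu=\lambda^2$. Outside $\Sigma$ we have \eqref{eq:ca2} with $\mu=\lambda^2$, $k=k_3$ and $l=k_2$. Since $\psi(\lambda)\le\cN(\lambda^2)+a(\lambda^2)\lambda^2$, at least one of
\begin{equation}\label{eq:alt}
\cN(\lambda^2)\ge\tfrac12\psi(\lambda)\qquad\text{and}\qquad a(\lambda^2)\lambda^2\ge\tfrac12\psi(\lambda)
\end{equation}
holds.

\textit{Case 1: The nonlocal phase $\eqref{eq:alt}_1$.} Here $(k_3-k_2)\cN(\lambda^2)\ge2c_1^2k_0\ge c_1^2k_3$, so the right-hand side of \eqref{eq:ca2} is nonpositive.

\textit{Case 2: The local phase $\eqref{eq:alt}_2$.} Here $\psi(\lambda^2)\ge a(\lambda^2)\lambda^4\ge\frac12\lambda^2\psi(\lambda)$. On $\{h_3>0\}$ we have $h_0\ge3\delta k_0\ge\delta k_3$, and therefore
\[ k_3h_3\le\delta^{-1}h_0^2\le\psi(\lambda)h_0^2\le2c_1\Gamma\lambda^{-2}h_0^2 . \]
Inserting this into \eqref{eq:ca2} completes the proof.
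\end{proof}

Transport prevents the set $\Sigma$ from being large. Compensated integrability was combined with level set arguments in a similar spirit in \cite{SS}.

\begin{lemma}\label{lem:thick}
Fix $t_*\in(0,T)$, and for $k>0$ and $0\le t_0<t_*$ put
\[ Y(k,t_0)\coloneqq\frac1{k^2}\int_{t_0}^{t_*}\!\!\int_{\T^3}\int(f-k)_+^2\,d\nu\,dxdt . \]
There is an absolute constant $p\ge1$ such that
\[ \big|\Sigma\cap\{t_0+\lambda^{-2}<t<t_*\}\big|\le c\lambda^pY(k_0,t_0)^{4/3}. \]
\end{lemma}
\begin{proof}
By \eqref{eq:hyd} we can choose $R=c\lambda^3$ such that $|\{f>k_2\}\setminus B_R|\le(2c_0\lambda^6)^{-1}$ at every $(t,x)$. Let $u\coloneqq h_1^2/k_0^2$. By convexity, \eqref{eq:carl} and the inequality $fh_1\le2\delta^{-1}h_0^2$,
\[ D_tu\le Q(f,u)+c\lambda^2k_0^{-2}\jb v^\gamma h_0^2 . \]
Let $0\le\varphi\in C_c^2(B_{2R})$. By \eqref{eq:vp},
\[ \left|\fint(\varphi'-\varphi)\,d\omega\right|\le c\|\varphi\|_{C^2}\min\{1,\theta^2\jb{v-v_*}^2\}, \]
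and the left-hand side vanishes unless $|v-v_*|\le cR\jb{v_*}$. Hence \eqref{eq:weak}, \eqref{eq:dbl} and \eqref{eq:mom} imply
\begin{equation}\label{eq:one}
\int\varphi D_tu\,dv\le cR^4\lambda^2\|\varphi\|_{C^2}\,k_0^{-2}\int h_0^2\,d\nu .
\end{equation}

We regard $f$ as a periodic function of $x\in\R^3$. For $t_0+\lambda^{-2}<t'<t_*$, take $\zeta\in C_c^\infty((t_0,t_*)\times B_{20};[0,1])$ with $\zeta=1$ on $[t_0+\lambda^{-2},t']\times[0,2\pi]^3$, with $|\nabla_x\zeta|\le1$, and with the one-sided bound $\partial_t\zeta\le2\lambda^2$. Put $V\coloneqq(1,v)$ and $J_\varphi\coloneqq\zeta\int\varphi uV\,dv$. The function
\[ \operatorname{div}_{t,x}J_\varphi=\int\varphi u\,D_t\zeta\,dv+\zeta\int\varphi D_tu\,dv \]
has integral zero, so its $L^1$ norm is twice that of its positive part. By \eqref{eq:one},
\[ \|\operatorname{div}_{t,x}J_\varphi\|_{L^1}\le cR^4\lambda^2\|\varphi\|_{C^2}Y(k_0,t_0). \]

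Let $0\le\chi\in C_c^\infty(B_{2R})$ with $\chi=1$ in $B_R$ and $\|\chi\|_{C^2}\le c$, and let $\mathbf A\coloneqq\zeta\int\chi u\,V\otimes V\,dv$. Its rows are $J_\chi$ and $J_{(2R+v_i)\chi}-2RJ_\chi$, $i=1,2,3$. Thus
\[ \|\operatorname{Div}\mathbf A\|_{L^1}\le cR^5\lambda^2Y(k_0,t_0). \]
For a bounded set $E\subset\R^3$ of positive measure we have $\det\int_EV\otimes V\,dv\ge|E|^6/c$. Indeed, this determinant is $|E|^4$ times the determinant of the covariance matrix of $E$. A volume preserving affine map makes that matrix scalar, and balls minimize the second moment among sets of given volume.

At a point of $\Sigma\cap\{\zeta=1\}$ we take $E=\{f>k_2\}\cap B_R$. Then $|E|\ge\lambda^{-6}/c$ and $u\ge\delta^2\ge\lambda^{-4}$ on $E$, so $\det\mathbf A\ge\lambda^{-52}/c$. Now apply Lemma~\ref{lem:serre} and let $t'\to t_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bdd}]
\textit{Step 1: Proof of \textup{(i)}.} By \eqref{eq:nc} there is $\mu\ge\mu_0$ with $\cN(\mu)\ge2c_1^2$. Let $k\coloneqq\max\{\|f_0\|_{L^\infty},2c_0E_0\mu^3\}$ and $l\coloneqq k/2$. By Chebyshev's inequality, \eqref{eq:ca2} holds at every $(t,x)$, and its right-hand side is nonpositive. Thus $\iint(f-k)_+^2\,dvdx$ is nonincreasing, and it vanishes at $t=0$.

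\textit{Step 2: An $L^2$ bound.} From now on we assume \eqref{eq:osg} and, without loss of generality, $\tau\le1$. Let $y(t)\coloneqq\iint f^2\,dvdx$. By \eqref{eq:ca1} with $k=0$,
\begin{equation}\label{eq:ode}
y'+\frac{2\psi(\mu)}{c_1}\iint f^2\,d\nu dx\le c\mu^5\qquad(\mu\ge\mu_0).
\end{equation}
When $y$ is large, we take $\mu=y^{1/5}/c$ with a large $c$ and obtain $y'\le-y\,\psi(y^{1/5}/c)/c_1$. By \eqref{eq:osg}, $y(t)\le c(\data,\tau)$ for $t\ge\tau/2$. Fix $t_*\in[\tau,T)$. Integrating \eqref{eq:ode} with $\mu=\mu_0$, we get
\begin{equation}\label{eq:start}
Y(k,t_*-\tau/2)\le c(\data,\tau)k^{-2}.
\end{equation}

\textit{Step 3: The recursion.} We use the notation of Lemmas~\ref{lem:phase} and \ref{lem:thick}. For $t\ge t_1\coloneqq t_0+\lambda^{-2}$ let
\[ \zeta(t)\coloneqq\min\big\{1,\lambda^{-2}(e^{\Gamma(t-t_1)}-1)\big\}. \]
Then $\zeta(t_1)=0$ and $\zeta'\le\Gamma(\zeta+\lambda^{-2})$. Moreover, $\zeta=1$ for $t\ge t_0+s(\lambda)$, where $s(\lambda)\coloneqq c\log\lambda/\psi(\lambda)$. Integrating $\frac d{dt}\big(\frac\zeta2\iint h_3^2\,dvdx\big)$ over $(t_1,t_*)$ and using Lemma~\ref{lem:phase}, we find
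\[ \frac\Gamma2\int_{t_1}^{t_*}\zeta\iint h_3^2\,d\nu dxdt\le\frac{c\,\Gamma}{\lambda^2}k_0^2Y(k_0,t_0)+c\lambda^{10}k_0^2\,|\Sigma\cap\{t_1<t<t_*\}| . \]
By Lemma~\ref{lem:thick}, whenever $t_0+s(\lambda)<t_*$,
\[ Y(k_3,t_0+s(\lambda))\le c\lambda^{-2}Y(k_0,t_0)+c\lambda^{p+10}Y(k_0,t_0)^{4/3}. \]
Set $P\coloneqq3(p+12)$. For $\lambda\ge c(\data)$ it follows that
\begin{equation}\label{eq:rec}
Y(k_0,t_0)\le\lambda^{-P}\quad\Longrightarrow\quad Y(k_3,t_0+s(\lambda))\le\lambda^{-P-1}.
\end{equation}

\textit{Step 4: Proof of \textup{(ii)}.} Given $\lambda_0>1$, let $\lambda_j\coloneqq\lambda_0^{(1+1/P)^j}$. Since $\psi$ is nondecreasing,
\[ \sum_{j\ge0}\frac{\log\lambda_j}{\psi(\lambda_j)}\le(P+1)\sum_{j\ge0}\int_{\lambda_{j-1}}^{\lambda_j}\frac{d\lambda}{\lambda\psi(\lambda)}\le(P+1)\int_{\sqrt{\lambda_0}}^\infty\frac{d\lambda}{\lambda\psi(\lambda)} . \]
By \eqref{eq:osg} we can fix $\lambda_0=\lambda_0(\data,\tau)$ so large that \eqref{eq:rec} holds for $\lambda\ge\lambda_0$, and
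\[ \sum_{j\ge0}s(\lambda_j)\le\frac\tau4,\qquad\prod_{j\ge0}\left(1+\frac{12c_1^2}{\psi(\lambda_j)}\right)\le2 . \]
By \eqref{eq:start} there is $k=k(\data,\tau)\ge1$ with $Y(k,t_*-\tau/2)\le\lambda_0^{-P}$. As $\lambda_j^{-P-1}=\lambda_{j+1}^{-P}$, we can iterate \eqref{eq:rec} indefinitely, and we obtain $Y(2k,t_*-\tau/4)=0$. Hence $f(t_*)\le2k$.
\end{proof}

\section{Decay for large velocities}\label{sec:4}
We use the barrier method of \cite{IMS}, arranged so that no pointwise bound on $b$ is needed. Here \eqref{eq:nc} is not assumed. We put $s_b\coloneqq\int\sin^2\frac\theta2\,d\beta>0$ and $c_*\coloneqq s_bm_0/32$.

\begin{lemma}\label{lem:touch}
There is $q_0=q_0(\data)$ such that for every $q\ge q_0$ there is $R_q=R_q(\data,q)\ge1$ with the following property. If $|v|\ge R_q$ and $z\mapsto|z|^qf(t,x,z)$ attains its maximum at $v$, then
\[ Q(f,f)(t,x,v)\le-c_*|v|^\gamma f(t,x,v). \]
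\end{lemma}
\begin{proof}
Let $q\ge7$ and $e\coloneqq v/|v|$, and let $\Theta\ge0$ be a smooth radial function equal to $|\cdot|^{-q}$ outside $B_{1/8}$. Then $f\le f(v)\Theta(\cdot/|v|)+f\one_{B_{|v|/8}}$, with equality at $v$. By \eqref{eq:carl},
\begin{equation}\label{eq:split}
Q(f,f)(v)\le f(v)\int f(z)|v-z|^\gamma\,\Xi(z/|v|)\,dz+J,
\end{equation}
where
\begin{align*}
\Xi(y)&\coloneqq c_b+\int\fint_{\omega\perp e-y}\big(\Theta(e+\eta|e-y|\omega)-1\big)\,d\omega\,\frac{d\beta}\varrho,\\
J&\coloneqq\iint f(z)|v-z|^\gamma\fint(f\one_{B_{|v|/8}})(v^\sharp)\,d\omega\,dz\,\frac{d\beta}\varrho .
\end{align*}

In $J$ we exchange the roles of $z-v$ and $v^\sharp-v$ by \eqref{eq:cv}:
\[ J=\int\eta^{-3-\gamma}\int_{B_{|v|/8}}f(v^\sharp)|v-v^\sharp|^\gamma\fint f(z)\,d\omega\,dv^\sharp\,\frac{d\beta}\varrho , \]
where now $z=v+\eta^{-1}|v-v^\sharp|\omega$ with $\omega\perp v-v^\sharp$. Since $|z-v^\sharp|=|v-v^\sharp|/\sin\frac\theta2$, we have $|z|\ge\frac34|v|/\sin\frac\theta2$. Hence $f(z)\le(\frac43\sin\frac\theta2)^qf(v)$, and
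\[ J\le c(\data)|v|^\gamma f(v)\int\theta^{-5}\big(\tfrac43\sin\tfrac\theta2\big)^q\,d\beta . \]
As $\frac43\sin\frac\pi4<1$, the last integral tends to zero as $q\to\infty$, by dominated convergence. We fix $q_0\ge7$ such that $J\le\frac12c_*|v|^\gamma f(v)$ for $q\ge q_0$.

Next,
\[ \Xi(0)=\int\big(\cos^{q-3-\gamma}\tfrac\theta2-1\big)\,d\beta\le-s_b . \]
By Taylor's formula, the circle average in the definition of $\Xi$ is at most $c\min\{1,\theta^2|e-y|^2\}$ in absolute value. Thus $\Xi$ is continuous at $0$, and $|\Xi(y)|\le c\psi(1+|y|)$. Choose $\ep\in(0,\frac12]$ with $\Xi\le-s_b/2$ in $B_\ep$; by rotation invariance, $\ep$ does not depend on $e$.

If $\ep|v|\ge R_0$, then by \eqref{eq:core} the region $|z|<\ep|v|$ contributes at most $-2c_*|v|^\gamma$ to the integral in \eqref{eq:split}. The remaining region contributes at most
\[ c\int f(z)|z|^\gamma\min\left\{\psi(\jb z),\frac{|z|^2}{|v|^2}\right\}dz . \]
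This is bounded by $cE_1$, and by $cE_0|v|^{-2}$ if $\gamma=0$. In both cases $\gamma>0$ and $\gamma=0$, it is at most $\frac12c_*|v|^\gamma$ once $R_q$ is large.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $q\ge q_0$ and $A_q\coloneqq\|\jb v^qf_0\|_{L^\infty}$.
\begin{itemize}
\item[(i)] We have $\jb v^qf\le ce^{ct}A_q$ with $c=c(\data,q)$.
\item[(ii)] If \eqref{eq:nc} holds, then $\jb v^qf\le c(\data,q,A_q)$.
\item[(iii)] If \eqref{eq:osg} holds and $\gamma>0$, then $\jb v^qf\le c(\data,q,\tau)$ for $t\ge\tau>0$.
\end{itemize}
\end{lemma}
\begin{proof}
In each case we compare $f$ with a barrier $g(t,v)$ which initially lies strictly above it. If $f<g$ fails at some later time, then by the rapid decay of $f$ there is a first contact point. At this point $f=g$ and $\nabla_xf=0$, and so
\begin{equation}\label{eq:contact}
\partial_tg\le Q(f,f).
\end{equation}

For (i), take $g=2A_qe^{Ct}\min\{1,R_q/|v|\}^q$. If the contact point has $|v|\ge R_q$, then $Q(f,f)\le0$ by Lemma~\ref{lem:touch}. Otherwise $f(t,x,\cdot)$ has a maximum at $v$, and \eqref{eq:carl} gives $Q(f,f)\le cR_q^\gamma g$. Both contradict \eqref{eq:contact} if $C$ is large.

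For (ii), we have $f\le L$ with $L$ given by Theorem~\ref{thm:bdd}(i). Take $g=(2A_q+LR_q^q)|v|^{-q}$. A contact point has $|v|\ge R_q$, and Lemma~\ref{lem:touch} contradicts \eqref{eq:contact}.

For (iii), we have $f\le L=L(\data,\tau)$ for $t\ge t_0\coloneqq\tau/2$ by Theorem~\ref{thm:bdd}(ii). For $t>t_0$ take
\[ g=L\left(\frac{r(t)}{|v|}\right)^q,\qquad r(t)\coloneqq R_q+\left(\frac{2q}{c_*\gamma(t-t_0)}\right)^{1/\gamma}. \]
A contact point has $|v|\ge r(t)$. There
\[ \frac{\partial_tg}g\ge-\frac q{\gamma(t-t_0)}\ge-\frac{c_*}2r(t)^\gamma>-c_*|v|^\gamma, \]
which again contradicts Lemma~\ref{lem:touch} and \eqref{eq:contact}.
\end{proof}

\section{Proof of Theorems~\ref{thm:prop} and \ref{thm:sm}}\label{sec:5}
In this section we work on a time interval $I$ on which
\begin{equation}\label{eq:decay}
\jb v^Nf\le C_N\qquad\text{for every }N\ge0 .
\end{equation}
We fix an integer $n\ge1$ and put
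\[ M\coloneqq3n+1,\qquad\ep\coloneqq\frac1{48(n+1)^2}. \]
Constants may now depend on $n$ and on finitely many of the $C_N$. For $t\in I$ we define
\begin{align*}
\cE_x&\coloneqq\int_{\T^3}\|\nabla_x^nf\|_8^2\,dx,&\cE_v&\coloneqq\int_{\T^3}\sum_\mu\Lambda(\mu)^{2n}\|P_\mu f\|_8^2\,dx,\\
\cD_x&\coloneqq\int_{\T^3}\|\nabla_x^nf\|_{\psi,8}^2\,dx,&\cD_v&\coloneqq\int_{\T^3}\sum_\mu\psi(\mu)\Lambda(\mu)^{2n}\|P_\mu f\|_8^2\,dx,
\end{align*}
and
\[ \cV\coloneqq\sum_{\kappa\ne0}|\kappa|^{2n+1/6}\phi(|\kappa|)^2\|f_\kappa\|_*^2,\qquad\cE\coloneqq\cE_x+\cE_v,\qquad\cX\coloneqq1+\cD_x+\cD_v+\cV . \]
All these quantities are finite and continuous in $t$.

\subsection{The nonlinear terms}
For $|\alpha|=n$ we have
\begin{equation}\label{eq:eqx}
D_t\partial_x^\alpha f=Q(f,\partial_x^\alpha f)+S_\alpha,\qquad S_\alpha\coloneqq\sum_{0\ne\alpha'\le\alpha}\binom\alpha{\alpha'}Q(\partial_x^{\alpha'}f,\partial_x^{\alpha-\alpha'}f).
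\end{equation}
In the velocity variable we use differences. For $\lambda=2,4,8,\dots$ and $l=1,2,3$, let $\sh g\coloneqq g(\cdot+e_l/\lambda)$ and $\df=\df_{\lambda,l}\coloneqq\sh-1$. Since $Q$ commutes with translations,
\begin{equation}\label{eq:eqv}
\begin{gathered}
D_t\df^Mf=Q(f,\df^Mf)+S_{\lambda,l}-\frac M\lambda\partial_{x_l}\sh\df^{M-1}f,\\
S_{\lambda,l}\coloneqq\sum_{j=1}^M\binom MjQ(\df^jf,\sh^j\df^{M-j}f).
\end{gathered}
\end{equation}
Convolutions with rescaled Schwartz kernels are uniformly bounded for $\|\cdot\|_N$, and $\sum_l|e^{i\xi_l/\lambda}-1|^{2M}\ge1/c$ for $\lambda/2\le|\xi|\le2\lambda$. Therefore
\begin{equation}\label{eq:diff}
\|\df_{\lambda,l}^jP_\mu g\|_N\le c\min\{1,\mu/\lambda\}^j\|P_\mu g\|_N,\qquad\|P_\lambda g\|_N\le c\sum_l\|P_\lambda\df_{\lambda,l}^Mg\|_N .
\end{equation}

The main step is that the source terms are sublinear in $\cX$. The pointwise interpolation in the proof is in the spirit of \cite{He}.

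\begin{lemma}\label{lem:sub}
At every $t\in I$,
\[ \int_{\T^3}\bigg(\sum_{|\alpha|=n}\|S_\alpha\|_{-\psi,8}^2+\sum_{\lambda,l}\Lambda(\lambda)^{2n}\|S_{\lambda,l}\|_{-\psi,8}^2+\|\nabla_x^nf\|_{*,8}^2\bigg)dx\le c\cX^{1-\ep}. \]
\end{lemma}
\begin{proof}
Let $\Delta_K$, $K=1,2,4,\dots$, be the Littlewood--Paley projections in $x$, and let $\cM$ be the Hardy--Littlewood maximal operator in $x$. Define
\begin{align*}
Z(x)^2&\coloneqq\sum_\mu\psi(\mu)\Lambda(\mu)^{2n}\|P_\mu f\|^2,\\
U(x)&\coloneqq1+\cM Z+\sup_{K\ge2,\ 0\le j\le n}K^{n-j}\Big(\|\nabla_x^j\Delta_Kf\|_\psi+K^{1/12}\phi(K)\|\nabla_x^j\Delta_Kf\|_*\Big).
\end{align*}
The maximal inequality and Plancherel's theorem give $\int U^2dx\le c\cX$. By H\"older's inequality, it suffices to bound the integrand in the statement by $cU^{2-2\ep}$. We fix $x$.

\textit{Step 1: The terms $S_{\lambda,l}$.} Let $A_\mu\coloneqq\|P_\mu f\|_{16}$. By \eqref{eq:decay} and \eqref{eq:int},
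\begin{equation}\label{eq:Amu}
A_\mu\le c,\qquad A_\mu\le c\big(Z\psi(\mu)^{-1/2}\Lambda(\mu)^{-n}\big)^{1-\ep}.
\end{equation}
Lemma~\ref{lem:tri}, \eqref{eq:LP} and \eqref{eq:diff} give
\[ \|S_{\lambda,l}\|_{-\psi,8}\le c\sum_{j=1}^M\sum_{\mu,\mu'}\Big[\mu^{-1/4}\min\{1,\mu/\lambda\}^j\min\{1,\mu'/\lambda\}^{M-j}\Big]\psi(\mu')^{1/2}A_\mu A_{\mu'} . \]
Let $\rho\coloneqq\max\{\mu,\mu'\}$. Since $j\ge1$, the square bracket is at most $\rho^{-1/4}(\rho/\lambda)^M$ if $\rho\le\lambda$, and at most $\rho^{-1/4}(\rho/\lambda)^{1/4}$ if $\rho>\lambda$. By \eqref{eq:Lam}, the ratio $\Lambda(\lambda)^n/\Lambda(\rho)^n$ is at most $(\lambda/\rho)^{3n}$ in the first case and $(\lambda/\rho)^n$ in the second. Hence we can sum over $\lambda$. There are at most $c\rho^{1/8}$ pairs $(\mu,\mu')$ with a given $\rho$, so \eqref{eq:Amu} yields
\begin{align*}
\sum_{\lambda,l}\Lambda(\lambda)^n\|S_{\lambda,l}\|_{-\psi,8}&\le c\sum_\rho\rho^{-1/8}\psi(\rho)^{1/2}\Lambda(\rho)^nA_\rho\\
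&\le cZ^{1-\ep}\sum_\rho\rho^{-1/8+(3n+1)\ep}\le cU^{1-\ep}.
\end{align*}

\textit{Step 2: Two intrinsic frequencies.} Define $K_0\ge K_1\ge1$ by
\[ K_0^n\phi(K_0)=U(x)=K_1^{n+1/12}\phi(K_1). \]
By \eqref{eq:Lam}, $U\le K_1^{n+1}$ and $K_1^{1/12}\le(K_0/K_1)^{n+1}$. Therefore
\begin{equation}\label{eq:gap}
K_1/K_0\le U^{-4\ep}.
\end{equation}
We will use the standard bound $\|\nabla_x^j\Delta_Kf(x)\|_\bullet\le cK^j\cM(\|f\|_\bullet)(x)$, which is valid for each of our norms in $v$.

This bound, \eqref{eq:decay} and the definition of $U$ give, for $0\le j\le n$,
\[ \|\nabla_x^j\Delta_Kf\|_*\le cK^j\min\{1,K_1/K\}^{n+1/12},\qquad\|\nabla_x^j\Delta_Kf\|_{*,16/\ep}\le cK^j . \]
We interpolate by \eqref{eq:int} and sum over $K$. Since $(n+\frac1{12})(1-\ep)>n$, we obtain
\begin{equation}\label{eq:first}
\|\nabla_x^jf\|_{*,16}\le cK_1^j\qquad(1\le j\le n).
\end{equation}
In particular, $\|\nabla_x^nf\|_{*,8}\le cK_1^n\le cU^{1-4\ep}$ by \eqref{eq:gap}.

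\textit{Step 3: The terms $S_\alpha$.} Splitting the last sum in \eqref{eq:LP} at $\mu=\ell(K_0)$, we find for every $y\in\T^3$
\[ \|f(y)\|_\psi\le c\big(\phi(K_0)+K_0^{-n}Z(y)\big). \]
Thus $\cM(\|f\|_\psi)(x)\le c\phi(K_0)$. Moreover, by \eqref{eq:decay} and the Cauchy--Schwarz inequality,
\[ \|f(y)\|_{\psi,16/\ep}\le c\sum_\mu\psi(\mu)^{1/2}\|P_\mu f(y)\|^{1/2}\le cZ(y)^{1/2}\le c(1+Z(y)). \]
Together with the definition of $U$, these bounds show that at $x$
\[ \|\nabla_x^i\Delta_Kf\|_\psi\le cK^i\phi(K_0)\min\{1,K_0/K\}^n,\qquad\|\nabla_x^i\Delta_Kf\|_{\psi,16/\ep}\le cK^iU \]
for $0\le i\le n-1$. We interpolate and sum again, now using $n(1-\ep)>n-1$:
\begin{equation}\label{eq:second}
\|\nabla_x^if\|_{\psi,16}\le cU^\ep(1+\log K_0)K_0^i\phi(K_0)\le cU^{1+2\ep}K_0^{i-n}.
\end{equation}
Finally, Lemma~\ref{lem:tri}, \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:gap} yield
\[ \|S_\alpha\|_{-\psi,8}\le c\sum_{j=1}^n\|\nabla_x^jf\|_{*,16}\|\nabla_x^{n-j}f\|_{\psi,16}\le cU^{1+2\ep}\frac{K_1}{K_0}\le cU^{1-2\ep}. \qedhere \]
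\end{proof}

\subsection{Energy estimates}
The linear term must be estimated with no loss of weight, since the dissipation may be too weak for interpolation. We use Young's inequality with a parameter depending on $\theta$, as in \cite{DM}.

\begin{lemma}\label{lem:lin}
For $g\in\mathcal S(\R^3)$ and $(t,x)\in I\times\T^3$,
\[ \int Q(f,g)\,g\jb v^{16}\,dv\le-\frac1c\|g\|_{\psi,8}^2+c\|g\|_8^2 . \]
\end{lemma}
\begin{proof}
Put $W\coloneqq\jb v^{16}$. In \eqref{eq:weak} we write
\[ 2g(g'W'-gW)=-\varrho\,(g'-\varrho^{-1}g)^2W'+(\varrho g'^2W'-g^2W)+g^2(\varrho^{-1}W'-W), \]
and we call the integrals of the three terms with respect to $\Pi_f$, in this order, $I_1,I_2,I_3$. By \eqref{eq:cv2}, $I_2=0$.

For $I_3$ we use
\[ \jb{v'}^2=\cos^2\tfrac\theta2\,\jb v^2+\sin^2\tfrac\theta2\,\jb{v_*}^2+\sin\theta\,|v-v_*|\,v_*\cdot\omega . \]
We take the eighth power. Odd powers of the last summand have mean zero in $\omega$, so
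\[ \fint(\varrho^{-1}W'-W)\,d\omega\le\big(\cos^{13-\gamma}\tfrac\theta2-1\big)W+c\theta^2\jb v^{14}\jb{v_*}^{16}. \]
As $\gamma\le2$, \eqref{eq:core} and \eqref{eq:decay} give $I_3\le-\frac1c\|g\|_{8+\gamma/2}^2+c\|g\|_8^2$.

For $I_1$, note that $(g'-\varrho^{-1}g)^2\ge\frac12(g'-g)^2-c\theta^2g^2$ and $W'\le W\jb{v_*}^{16}$. By Lemma~\ref{lem:coer},
\[ I_1\le-\tfrac1c\|g\|_{\psi,8}^2+c\|g\|_{8+\gamma/2}^2 . \]
Since $I_1\le0$, we have $I_1+I_3\le\delta I_1+I_3$ for every $\delta\in(0,1)$. A small $\delta$ gives the assertion.
\end{proof}

\begin{lemma}\label{lem:en}
For all $t_0<t_1$ in $I$,
\begin{equation}\label{eq:en1}
\cE(t_1)+\int_{t_0}^{t_1}\cX\,dt\le c\big(1+\cE(t_0)\big)+c\int_{t_0}^{t_1}(1+\cE)\,dt .
\end{equation}
Moreover, there are $p_n>0$, depending only on $n$, and a constant $c_2$ such that
\begin{equation}\label{eq:en2}
\cE\le\frac{c_2}{\psi(\lambda)}\cX+c_2\lambda^{p_n}\qquad\text{for all }\lambda\ge1 .
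\end{equation}
\end{lemma}
\begin{proof}
We test \eqref{eq:eqx} with $\jb v^{16}\partial_x^\alpha f$. Lemmas~\ref{lem:sub} and \ref{lem:lin} and Young's inequality give
\begin{equation}\label{eq:e1}
\cE_x(t_1)+\int_{t_0}^{t_1}\cD_x\,dt\le c\cE_x(t_0)+c\int_{t_0}^{t_1}(\cE+\cX^{1-\ep})\,dt .
\end{equation}
By Lemma~\ref{lem:tri}, $\|Q(f,\partial_x^\alpha f)\|_{-\psi}\le c\|\partial_x^\alpha f\|_{\psi,8}$. Hence Lemma~\ref{lem:av}, applied to $\partial_x^\alpha f$, yields
\begin{equation}\label{eq:e2}
\int_{t_0}^{t_1}\cV\,dt\le c\cE_x(t_0)+c\int_{t_0}^{t_1}(\cD_x+\cX^{1-\ep})\,dt .
\end{equation}

Next we test \eqref{eq:eqv} with $\Lambda(\lambda)^{2n}\jb v^{16}\df^Mf$ and sum over $\lambda$ and $l$. By \eqref{eq:Lam} and the choice of $M$,
\[ \sum_\lambda\lambda^{-i}\Lambda(\lambda)^{2n}\min\{1,\mu/\lambda\}^{2(M-i)}\le c\mu^{-i}\Lambda(\mu)^{2n}\qquad(i=0,1). \]
In view of \eqref{eq:LP} and \eqref{eq:diff}, we thus have
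\begin{align*}
1+\sum_{\lambda,l}\Lambda(\lambda)^{2n}\int\|\df^Mf\|_8^2\,dx&\eqsim1+\cE_v,\\
1+\sum_{\lambda,l}\Lambda(\lambda)^{2n}\int\|\df^Mf\|_{\psi,8}^2\,dx&\eqsim1+\cD_v .
\end{align*}
By Plancherel's theorem in $x$, the last term in the equation \eqref{eq:eqv} contributes at most
\begin{align*}
c\sum_{\kappa,\lambda,l}\frac{|\kappa|}\lambda\Lambda(\lambda)^{2n}\|\df^{M-1}f_\kappa\|_8^2&\le c\sum_{\kappa,\mu}|\kappa|\Lambda(\mu)^{2n-1}\psi(\mu)\|P_\mu f_\kappa\|_8^2\\
&\le c\,\cD_x^{1/(2n)}\cD_v^{1-1/(2n)} .
\end{align*}
Using Lemmas~\ref{lem:sub} and \ref{lem:lin} and Young's inequality once more, we arrive at
\begin{equation}\label{eq:e3}
\cE_v(t_1)+\int_{t_0}^{t_1}\cD_v\,dt\le c\big(1+\cE_v(t_0)\big)+c\int_{t_0}^{t_1}(\cE+\cD_x+\cX^{1-\ep})\,dt .
\end{equation}
We add \eqref{eq:e2}, \eqref{eq:e3} and a large multiple of \eqref{eq:e1}, and then absorb $\cX^{1-\ep}$ by Young's inequality. This proves \eqref{eq:en1}.

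For \eqref{eq:en2}, we split the velocity frequencies at $\lambda$:
\[ \cE_v\le\frac{\cD_v}{\psi(\lambda)}+c\lambda^{6n},\qquad\cE_x\le\frac{\cD_x}{\psi(\lambda)}+\lambda^{1/2}\int\|\nabla_x^nf\|_{*,8}^2\,dx . \]
By Lemma~\ref{lem:sub}, the last term is at most $c\lambda^{1/2}\cX^{1-\ep}\le\lambda^{-2}\cX+c\lambda^{3/\ep}$. Since $\psi(\lambda)\le\lambda^2$, the proof is complete.
\end{proof}

\subsection{Conclusion}
Since $\Lambda(\mu)\ge\mu$, we have $\|f(t)\|_{H^n(\T^3\times\R^3)}^2\le c\cE(t)$. By interpolation with \eqref{eq:decay}, bounds on $\cE$ for every $n$ give bounds on every $\jb v^q\nabla_{x,v}^jf$. Lemma~\ref{lem:tri} and the Leibniz rule show that $Q$ is a continuous bilinear map on $\mathcal S(\R^3)$, so time derivatives are then controlled by \eqref{eq:B}. In both theorems it is therefore enough to bound $\cE$ for each fixed $n$.

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
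If $T<\infty$, then \eqref{eq:decay} holds on $I=[0,T)$ by Lemma~\ref{lem:decay}(i). The first assertion follows from \eqref{eq:en1} and Gronwall's inequality.

Now assume \eqref{eq:nc}. By Lemma~\ref{lem:decay}(ii), the constants in \eqref{eq:decay} do not depend on $T$. Using \eqref{eq:en2} with a large fixed $\lambda$, we absorb the integral of $\cE$ in \eqref{eq:en1}:
\begin{equation}\label{eq:en3}
\cE(t_1)+\int_{t_0}^{t_1}\cX\,dt\le c_3\big(1+\cE(t_0)\big)\qquad\text{if }0\le t_1-t_0\le1 .
\end{equation}
For $L\ge4c_2$ put
\[ \lambda_L\coloneqq\left(\frac L{4c_2}\right)^{1/p_n},\qquad\tau_L\coloneqq\frac{16c_2c_3}{\psi(\lambda_L)}, \]
and choose $L_*\ge4c_2$ such that $\tau_L\le1$ for $L\ge L_*$.

Suppose that $\cE(t_0)\le L$ with $L\ge L_*$. By \eqref{eq:en3}, $\cE\le2c_3L$ on $I\cap[t_0,t_0+\tau_L]$. If $t_0+\tau_L\in I$, then by \eqref{eq:en2} and \eqref{eq:en3} the mean of $\cE$ over the second half of this interval is at most $L/4+L/4$. Thus
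\begin{equation}\label{eq:half}
\cE(t_1)\le L/2\qquad\text{for some }t_1\in[t_0+\tau_L/2,t_0+\tau_L].
\end{equation}
Repeating the argument from $t_1$ with the same $L$, we conclude that
\begin{equation}\label{eq:stay}
\cE(t_0)\le L,\quad L\ge L_*\qquad\Longrightarrow\qquad\cE\le2c_3L\quad\text{on }[t_0,T).
\end{equation}
It remains to take $t_0=0$ and $L=\max\{L_*,\cE(0)\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sm}]
Let $I\coloneqq[\tau/2,T)$ with $\tau<T$. Then \eqref{eq:decay} holds with constants of the required type, by Lemma~\ref{lem:decay}(iii) if $\gamma>0$ and by Lemma~\ref{lem:decay}(ii) if $\gamma=0$. Hence \eqref{eq:half} and \eqref{eq:stay} are available on $I$.

Condition \eqref{eq:osg} implies $\sum_j\tau_{2^j}<\infty$. Choose $j_0$ with $2^{j_0}\ge L_*$ and $\sum_{j>j_0}\tau_{2^j}\le\tau/2$. We have $\cE(\tau/2)\le2^J$ for some integer $J>j_0$. Applying \eqref{eq:half} successively with $L=2^J,2^{J-1},\dots,2^{j_0+1}$, we reach a time $t_0\le\tau$ at which $\cE(t_0)\le2^{j_0}$. By \eqref{eq:stay}, $\cE\le2^{j_0+1}c_3$ on $[\tau,T)$, and this bound does not depend on $J$.
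\end{proof}

\end{document}
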